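\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\lambda}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Sharp integrability for monotone mappings]{Sharp higher integrability for monotone quasiconformal mappings in every dimension}
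\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a vector field on a domain in $\R^n$ whose symmetrized derivative has nonnegative eigenvalues with ratio at most $H$. We prove that $Df$ lies locally in weak $L^{nH/(H-1)}$ and that this exponent is sharp. Nothing is assumed about the antisymmetric part of $Df$. It follows that $\delta$-monotone mappings belong to $W^{1,p}_{\loc}$ for all $p<\frac n2\bigl(1+(1-\delta^2)^{-1/2}\bigr)$ and satisfy Astala's distortion estimates in every dimension. The exponent is the one conjectured by Iwaniec and Martin for linear dilatation $H$. Their conjecture for arbitrary quasiconformal mappings is not settled here.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Common notation}
\begin{tabular}{ll}
$n$, $m$ & the dimension $n\ge2$, and $m:=n-1$;\\
$H$, $p_H$ & a number $1<H<\infty$, and $p_H:=nH/(H-1)$;\\
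$C$, $c$ & positive constants depending on $n$ and $H$ only,\\
& unless stated otherwise;\\
$\T^n$ & the torus $\R^n/\Z^n$, of measure one;\\
$A:M$, $|A|$ & the product $\tr(A^tM)$ and the associated norm;\\
$\la_i(A)$ & the eigenvalues of a symmetric $A$, in increasing order;\\
$\sigma_j(A)$ & the $j$-th elementary symmetric function of the eigenvalues;\\
$\cof A$ & the cofactor matrix, that is, the gradient of $\det$ at $A$;\\
$\cE f$ & the strain $\frac12(Df+Df^t)$ of a vector field $f$.
\end{tabular}

\section{Introduction}
\label{s1}

Much of the interest in the exact $L^p$ norms of singular integrals comes from a question about mappings: how integrable is the derivative of a quasiconformal map? Gehring \cite{Geh} showed that in $\R^n$ it lies in $L^p_{\loc}$ for some $p>n$. In the plane, Astala \cite{Ast} found the exact range, $p<2K/(K-1)$. To reach the exact range in space, Iwaniec and Martin \cite{IM} studied the Beurling--Ahlfors operator $\cS$ on differential forms. They conjectured that its norm is $p^*-1$, where $p^*=\max\{p,p/(p-1)\}$, as Iwaniec \cite{Iw} had done in the plane.

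Petermichl, Slavin and Wick \cite{PSW} obtained $\|\cS\|_{p\to p}\le n(p^*-1)$ by duality and a Bellman function, and Hyt\"onen \cite{Hyt} obtained the factor $n/2+1$ in place of $n$. Recently Agazzi et al.\ \cite{Ag} proved the planar conjecture and announced that their argument extends to forms. Building on it, Huang, Kai and Li \cite{HKL} showed that the outer distortion inequality $\|Df\|^n\le K\det Df$ puts $Df$ locally in weak $L^{nK/(K-1)}$, in every dimension.

These results do not answer the question in the form in which Iwaniec and Martin asked it. They measure distortion by the \emph{linear dilatation} $H$, the ratio of the extreme singular values of $Df$, and predict that
\begin{equation}
\label{conj}
Df\in L^p_{\loc}\qquad\text{for all } p<\frac{nH}{H-1};
\end{equation}
see \cite[Conjecture 0.9]{IM} and the discussion in \cite{HKL}. A map of linear dilatation $H$ can have outer dilatation $H^{n-1}$, so the theorem of \cite{HKL} gives \eqref{conj} with $H^{n-1}$ in place of $H$. In even dimensions, the exact norm of $\cS$ gives it with $H^{n/2}$. Thus for $n\ge3$ the gain over the exponent $n$ that these methods provide is smaller than the predicted gain $n/(H-1)$ by a power of $H$.

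In this paper we remove that loss for monotone mappings. We show that, in every dimension and for every $H>1$,
$$
\la_n(\cE f)\le H\la_1(\cE f)\quad\Longrightarrow\quad Df\in L^{nH/(H-1),\infty}_{\loc}.
$$
The hypothesis involves only the symmetric part of $Df$, and $f$ need not be a gradient. It holds for the $\delta$-monotone mappings, a class of quasiconformal maps studied by Kovalev \cite{Kov}, with $H$ equal to the best bound for the linear dilatation in that class. So the sharp exponent for the class is exactly the one in \eqref{conj}. We have not been able to remove monotonicity, and we do not prove \eqref{conj} for arbitrary quasiconformal maps.

As in \cite{PSW}, the estimate is by duality and rests on a Bellman function, but the test object is nonlinear. For a periodic field $v$ and a matrix field $A=\kappa I+D^2\vf$, with $\vf$ periodic, one has
$$
\int_{\T^n}\cE v:\cof A=\kappa^{n-1}\int_{\T^n}\dv v .
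$$
We prescribe the integrand on the left by solving an $(n-1)$-Hessian equation with respect to the metric $\cE v$. The solution has at most one nonpositive eigenvalue. A Bellman function built from Morse theory then gives a sharp upper bound for $\kappa$.

Several of the ingredients come from earlier work. Quasiconvex functions of Hessians defined through the index go back to \v Sver\'ak \cite{Sv}. Guerra \cite{Gu} used Morse theory to prove the quasiconvexity of Burkholder's function \cite{Bu} on symmetric $2\times2$ matrices. Chen, Trudinger and Wang \cite{CTW} used Morse inequalities for Hessian integrals in their proof of Pucci's conjecture, and Lemma \ref{Morse} below is a periodic version of one of theirs. Integration of such inequalities over a scale parameter is due to Baernstein and Montgomery-Smith \cite{BMS}. Testing a constrained field against the solution of a Monge--Amp\`ere or Hessian equation appears in the work of Serre \cite{Se} and of Hung and Wu \cite{HW}. What we add is the choice of the equation, which makes these tools apply to fields that are not gradients, and the size estimate that yields the sharp exponent together with its endpoint.

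Section \ref{s2} fixes the definitions and states the results. In Section \ref{s3} they are deduced from an estimate for Hessians, Theorem \ref{MainEst}. That estimate is proved in Section \ref{s4}, where the Bellman function is constructed. Section \ref{s5} describes what is left open.

\section{Basic objects and main results}
\label{s2}

\subsection{Basic definitions}
\label{s2.1}
Consider the set of symmetric $n\times n$ matrices
$$
\cK_H:=\{M:\ \la_n(M)\le H\la_1(M)\}.
$$
Since $\la_n$ is convex and $\la_1$ is concave, $\cK_H$ is a closed convex cone. Since $H>1$, its nonzero elements are positive definite.

Let $\Omega\subset\R^n$ be open. We say that $f\in L^1_{\loc}(\Omega;\R^n)$ has \emph{$H$-pinched strain} if, for every nonnegative $\omega\in C_c^\infty(\R^n)$, the strain $\cE(f*\omega)$ lies in $\cK_H$ wherever the convolution is defined. For $f\in W^{1,1}_{\loc}$ this means that $\cE f\in\cK_H$ almost everywhere.

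Let $0<\delta<1$. A continuous map $f:\Omega\to\R^n$ is \emph{$\delta$-monotone} if
$$
\langle f(x)-f(y),x-y\rangle\ge\delta\,|f(x)-f(y)|\,|x-y|,\qquad x,y\in\Omega .
$$
A nonconstant $\delta$-monotone map on a convex domain is quasiconformal \cite{Kov}. To $\delta$ we attach the numbers
\begin{equation}
\label{Hdelta}
k:=\sqrt{1-\delta^2},\qquad H:=\frac{1+k}{1-k},\qquad\text{so that}\quad p_H=\frac n2\Bigl(1+\frac1k\Bigr).
\end{equation}

The model for everything below is the radial stretch $f_0(x)=x|x|^{1/H-1}$. Its derivative is symmetric. The eigenvalues are $|x|^{1/H-1}$, with multiplicity $m$, and $H^{-1}|x|^{1/H-1}$. Hence $f_0$ has $H$-pinched strain, while $|Df_0|^{p_H}$ is a constant multiple of $|x|^{-n}$.

On the dual side we use the following operator on symmetric matrices:
$$
\cP(A):=\min\{M:\cof A\ :\ M=M^t,\ I\le M\le HI\}.
$$
Thus $\cP(A)$ is the sum of the positive eigenvalues of $\cof A$ plus $H$ times the sum of the negative ones. We write $\cP(A)_+:=\max\{\cP(A),0\}$.

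\subsection{Statement of main results}
\label{s2.2}
Our main result is the following.

\begin{thm}
\label{MainResult}
Let $f$ have $H$-pinched strain in $\Omega$. Then $f\in W^{1,p}_{\loc}(\Omega;\R^n)$ for all $1\le p<p_H$. Moreover, for every ball $B$ of radius $r$ with $\overline{4B}\subset\Omega$ and every $t>0$,
\begin{equation}
\label{weak}
\frac{|\{x\in B:|Df(x)|>t\}|}{|B|}\le C\left(\frac1{rt}\cdot\frac1{|4B|}\int_{4B}|f|\right)^{p_H}.
\end{equation}
\end{thm}

The map $f_0$ shows that $p_H$ cannot be increased and that the weak estimate cannot be replaced by a strong one. For quasiconformal maps we obtain the following statement, in which $\dim$ is Hausdorff dimension and $J_f=\det Df$.

\begin{cor}
\label{MonCor}
Let $f:\Omega\to\R^n$ be $\delta$-monotone, and let $H$ be given by \eqref{Hdelta}.
\begin{itemize}
\item[(i)] $Df\in L^{p_H,\infty}_{\loc}(\Omega)$, and the exponent is sharp in this class.
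\item[(ii)] For every compact $Q\subset\Omega$ there is a constant $C_{f,Q}$ such that
$$
|f(E)|\le C_{f,Q}\,|E|^{1/H}\qquad\text{for all measurable } E\subset Q.
$$
\item[(iii)] If $f$ is injective, then $1/J_f\in L^{1/(H-1),\infty}_{\loc}(\Omega)$, and for every $E\subset\Omega$ with $\dim E>0$,
$$
\frac1H\left(\frac1{\dim E}-\frac1n\right)\le\frac1{\dim f(E)}-\frac1n\le H\left(\frac1{\dim E}-\frac1n\right).
$$
\end{itemize}
\end{cor}

Both results come from an estimate in which the field $f$ does not appear.

\begin{thm}
\label{MainEst}
Let $\kappa>0$, $\vf\in C^\infty(\T^n)$ and $A=\kappa I+D^2\vf$. Suppose that $\la_2(A)>0$ and $\cP(A)\le1$ everywhere. Then
$$
\kappa^{m}\le C\left(\int_{\T^n}\cP(A)_+\right)^{1-1/p_H}.
$$
\end{thm}

\section{Estimates for fields with pinched strain}
\label{s3}

Throughout this section we take Theorem \ref{MainEst} for granted. The essential case is the periodic one.

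\begin{prop}
\label{MainProp}
Let $v\in C^\infty(\R^n;\R^n)$ have $\Z^n$-periodic derivative, and suppose that $\cE v\in\cK_H\setminus\{0\}$ everywhere. Then for every measurable $E\subset\T^n$,
$$
\int_E\dv v\le C\,|E|^{1-1/p_H}\int_{\T^n}\dv v .
$$
\end{prop}

\subsection{A Hessian equation and a duality identity}
\label{s3.1}
We need an existence theorem of G.~Sz\'ekelyhidi \cite{Sz}. A real $(1,1)$-form on a Hermitian manifold $(X,\alpha)$ is called \emph{$j$-positive} if the functions $\sigma_1,\dots,\sigma_j$ of its eigenvalues with respect to $\alpha$ are positive everywhere.

\begin{thm*}[\cite{Sz}]
Let $(X,\alpha)$ be a compact connected Hermitian manifold of complex dimension $n$, let $1\le j\le n$, and let $\chi$ be a smooth $j$-positive form. For every smooth $G>0$ there are a number $b>0$ and a smooth real function $u$ such that $\chi+i\partial\bar\partial u$ is $j$-positive and its eigenvalues with respect to $\alpha$ satisfy $\sigma_j=bG$.
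\end{thm*}

We use it in the following real form.

\begin{lm}
\label{Solve}
Let $M$ be a smooth field of positive definite symmetric matrices on $\T^n$, and let $F>0$ be a smooth function on $\T^n$. There are $\kappa>0$ and $\vf\in C^\infty(\T^n)$ such that $A=\kappa I+D^2\vf$ satisfies
$$
M:\cof A=F\qquad\text{and}\qquad\la_2(A)>0\qquad\text{on }\T^n .
$$
\end{lm}

\begin{proof}
On $X=\C^n/(\Z^n+i\Z^n)$, with coordinates $z=x+iy$, put
$$
\alpha=i\sum_{j,l}M_{jl}(x)\,dz_j\wedge d\bar z_l,\qquad\chi=i\sum_j dz_j\wedge d\bar z_j,\qquad G=\frac{F(x)}{\det M(x)} .
$$
The form $\chi$ is positive, so the theorem applies with $j=m$ and gives $b$ and $u$.

We claim that $u$ does not depend on $y$. Any translate $u'$ of $u$ in the $y$ variables is another solution with the same $b$. The cone of Hermitian matrices on which $\sigma_1,\dots,\sigma_m$ are positive is convex, and the derivative of $\sigma_m$ is positive definite on it \cite{Ga}. Subtracting the two equations, we find that $u-u'$ solves a linear elliptic equation with no term of order zero. By the strong maximum principle $u-u'$ is constant, and the constant is zero because $u$ and $u'$ have the same mean.

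The matrix of $\chi+i\partial\bar\partial u$ is therefore $A_0=I+\frac14D^2u(x)$. The polynomial
$$
t\mapsto\det(A_0+tM)=\det M\,\sum_{j=0}^n\sigma_j(M^{-1}A_0)\,t^{n-j}
$$
has derivative $M:\cof A_0$ at $t=0$. Hence $M:\cof A_0=bF$. The coefficients of $t,\dots,t^n$ are positive, so the polynomial has at most one root in $[0,\infty)$, counted with multiplicity. This says that $M^{-1/2}A_0M^{-1/2}$ has at most one nonpositive eigenvalue. By the law of inertia the same is true of $A_0$. It remains to take $\kappa=b^{-1/m}$ and $A=\kappa A_0$.
\end{proof}

Recall that if $g:\R^n\to\R^n$ is smooth and $Dg$ is periodic, then
\begin{equation}
\label{null}
\int_{\T^n}\det Dg=\det\int_{\T^n}Dg .
\end{equation}

\begin{lm}
\label{Pair}
Let $A=\kappa I+D^2\vf$ with $\vf\in C^\infty(\T^n)$, and let $v$ be a smooth field with periodic derivative. Then
$$
\int_{\T^n}\cE v:\cof A=\kappa^{m}\int_{\T^n}\dv v .
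$$
\end{lm}

\begin{proof}
Apply \eqref{null} to $g(x)=\kappa x+\nabla\vf(x)+tv(x)$ and differentiate at $t=0$. This gives the identity with $Dv$ in place of $\cE v$. Since $\cof A$ is symmetric, $Dv:\cof A=\cE v:\cof A$.
\end{proof}

\subsection{Estimating the derivative by duality}
\label{s3.2}

\begin{proof}[Proof of Proposition \ref{MainProp}]
Put $M=\cE v$. Let $w$ be a smooth function on $\T^n$ with $0<w\le1$, and let $A=\kappa I+D^2\vf$ be given by Lemma \ref{Solve} for
$$
F=\frac{w\,\tr M}{nH}.
$$
Since $M\in\cK_H$, we have $F\le w\la_1(M)$ and $I\le M/\la_1(M)\le HI$. Therefore
$$
\cP(A)\le\frac{M:\cof A}{\la_1(M)}=\frac F{\la_1(M)}\le w\le1 .
$$
Lemma \ref{Pair} and Theorem \ref{MainEst} now give
$$
\frac1{nH}\int_{\T^n}w\,\dv v=\int_{\T^n}M:\cof A=\kappa^m\int_{\T^n}\dv v\le C\left(\int_{\T^n}w\right)^{1-1/p_H}\int_{\T^n}\dv v .
$$
Let $w$ tend to the characteristic function of $E$ in $L^1$.
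\end{proof}

\begin{proof}[Proof of Theorem \ref{MainResult}]
After a translation and a dilation we may assume that $B$ is centered at the origin and that $r=1/8$. Put $S=\int_{4B}|f|$; we may assume $S>0$. For $\ve<r$ let $f_\ve$ be the standard mollification of $f$. It is smooth on $3B$, its strain lies in $\cK_H$ there, and $\int_{3B}|f_\ve|\le S$.

We first bound $f_\ve$. Since $\cE f_\ve\ge0$ on the convex set $3B$,
$$
\langle f_\ve(x),y-x\rangle\le\langle f_\ve(y),y-x\rangle,\qquad x,y\in3B .
$$
Fix $x\in2B$ and a unit vector $\theta$, and average over $y$ in the ball with center $x+r\theta/2$ and radius $r/2$. We obtain $\langle f_\ve(x),\theta\rangle\le CS$. Thus $|f_\ve|\le CS$ on $2B$.

Fix $\eta\in C_c^\infty(2B)$ with $0\le\eta\le1$ and $\eta=1$ on $B$, and put $g=\eta f_\ve$. Then $\cE g=\eta\,\cE f_\ve+N$, where $N$ is the symmetric part of $f_\ve\otimes\nabla\eta$. There is $C_0=C_0(n)>0$ such that the eigenvalues of $N$ lie in $[-C_0S,C_0S]$. With $C_1=C_0(H+1)/(H-1)$, the matrix $N+C_1SI$ is then a nonzero element of $\cK_H$.

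Let $v$ be the sum of $C_1Sx$ and the periodization of $g$. On the cube $(-\frac12,\frac12)^n$,
$$
\cE v=\eta\,\cE f_\ve+(N+C_1SI)\in\cK_H\setminus\{0\},
$$
because $\cK_H$ is a convex cone of nonnegative matrices. Also $\int_{\T^n}\dv v=nC_1S$ and $|\cE v|\le\dv v$. Proposition \ref{MainProp} therefore yields
$$
\int_E|\cE g|\le CS\,|E|^{1-1/p_H}
$$
for every measurable subset $E$ of the cube. Since $g$ is supported in the cube, $\cE g$ has norm at most $CS$ in $L^{p_H,\infty}(\R^n)$.

The full derivative is recovered by Riesz transforms. From the identity $\Delta g=2\dv\cE g-\nabla\tr\cE g$ we get
$$
\partial_jg_i=R_jR_i\tr\cE g-2\sum_lR_jR_l(\cE g)_{il}.
$$
The Riesz transforms are bounded on $L^{p_H,\infty}(\R^n)$, by interpolation. As $g=f_\ve$ on $B$, it follows that
\begin{equation}
\label{setbound}
\int_E|Df_\ve|\le CS\,|E|^{1-1/p_H},\qquad E\subset B,
\end{equation}
uniformly in $\ve$. In particular $Df_\ve$ is bounded in $L^p(B)$ for each $p<p_H$. Letting $\ve\to0$, we conclude that $f\in W^{1,p}(B)$ for these $p$ and that \eqref{setbound} holds for $Df$. The choice $E=\{x\in B:|Df(x)|>t\}$ gives \eqref{weak}.
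\end{proof}

\subsection{Monotone quasiconformal mappings}
\label{s3.3}
The next lemma connects $\delta$ with $H$. Its second assertion is not needed for the proofs; it shows that the exponent in Corollary \ref{MonCor} is the one in \eqref{conj}.

\begin{lm}
\label{Angle}
Let $L\ne0$ be a real $n\times n$ matrix with $\langle L\xi,\xi\rangle\ge\delta|L\xi||\xi|$ for all $\xi\in\R^n$, and let $k$ and $H$ be as in \eqref{Hdelta}. Then $\frac12(L+L^t)\in\cK_H$, and the ratio of the extreme singular values of $L$ is at most $H$.
\end{lm}

\begin{proof}
Let $a\le b$ be the extreme eigenvalues of $\frac12(L+L^t)$. Compress $L$ to the plane spanned by two corresponding orthonormal eigenvectors, and identify that plane with $\C$. The compression satisfies the same inequality as $L$. It has the form $z\mapsto\alpha z+\gamma\bar z$, where $\re\alpha=(a+b)/2$ and $|\gamma|=(b-a)/2$. So the circle with center $\alpha$ and radius $|\gamma|$ lies in the sector $\{\re\zeta\ge\delta|\zeta|\}$. The sector is convex and symmetric about the real axis, and hence it also contains the circle with center $\re\alpha$ and radius $|\gamma|$. Therefore $|\gamma|\le k\re\alpha$, which is $b\le Ha$.

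The symmetric part of $L$ is nonzero by the hypothesis, so it is positive definite and $L$ is invertible. Let $h$ be the ratio of the extreme singular values, and let $\xi_1,\xi_n$ be orthonormal singular vectors for the smallest and the largest one. The vectors $\sqrt h\,\xi_1\pm\xi_n$ enclose the angle $2\arctan(1/\sqrt h)$, and their images enclose the angle $2\arctan\sqrt h$. No vector is turned by more than $\arcsin k$. Hence $\arctan\sqrt h-\arctan(1/\sqrt h)\le\arcsin k$. Taking sines, we get $(h-1)/(h+1)\le k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MonCor}]
(i) By the triangle inequality, the convolution of $f$ with a nonnegative test function is again $\delta$-monotone. Its derivative at each point either vanishes or satisfies the hypothesis of Lemma \ref{Angle}. So $f$ has $H$-pinched strain, and Theorem \ref{MainResult} applies.

For sharpness we check that $f_0$ is $\delta$-monotone. At each $x\ne0$ a positive multiple of $Df_0(x)$ is symmetric with eigenvalues $1\pm k$. Hence $Df_0(x)\xi$ lies in the convex cone of vectors that make an angle of at most $\arcsin k$ with $\xi$. Integration along segments that avoid the origin, and continuity, give the claim.

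(ii) Since $f$ is continuous and belongs to $W^{1,p}_{\loc}$ for some $p>n$, we have $|f(E)|\le\int_E|J_f|$. By (i), $J_f$ lies in $L^{H/(H-1),\infty}(Q)$, so the integral is at most $C_{f,Q}|E|^{1/H}$.

(iii) The set $f(\Omega)$ is open, and $f^{-1}$ is a continuous $\delta$-monotone map on it. Apply (ii) to $f^{-1}$ and the set $f(E)$, where $E=\{x\in Q:|J_f(x)|<t\}$. With a constant $C'$ depending on $f$ and $Q$, this gives
$$
|E|^H\le C'|f(E)|\le C't\,|E| .
$$
Thus $|E|\le(C't)^{1/(H-1)}$, which is the first assertion.

A continuous map in $W^{1,p}_{\loc}$ with $p>n$ satisfies
$$
\dim f(E)\le\frac{p\,\dim E}{p-n+\dim E};
$$
see \cite{GV,Ka}. Letting $p\uparrow p_H$, we obtain the left inequality in (iii). The same argument for $f^{-1}$ shows that $\dim f(E)>0$ and gives the right inequality.
\end{proof}

\section{The Bellman function proof of Theorem \ref{MainEst}}
\label{s4}

Set
\begin{equation}
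\label{beta}
\beta:=\frac n{mH+1}.
\end{equation}
Then $0<\beta<1$, and
\begin{equation}
\label{betaid}
\frac\beta{n-\beta}=\frac1{mH},\qquad\frac m{n-\beta}=1-\frac1{p_H}.
\end{equation}
Theorem \ref{MainEst} follows from the existence of a function with suitable size and convexity properties.

\begin{thm}
\label{Bellman}
There is a continuous function $\cB$ on the set of symmetric matrices with $\la_2>0$ such that
\begin{itemize}
\item[(i)] $\cB(\kappa I)\ge c\,\kappa^{n-\beta}$ for all $\kappa>0$;
\item[(ii)] $\cB(A)\le C\,\cP(A)_+$ whenever $\cP(A)\le1$;
\item[(iii)] if $\kappa>0$, $\vf\in C^\infty(\T^n)$, and $A=\kappa I+D^2\vf$ has $\la_2(A)>0$ everywhere, then
$$
\int_{\T^n}\cB(A)\ge\cB(\kappa I).
$$
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{MainEst}]
Using (i), (iii) and (ii), in this order, we get
$$
c\,\kappa^{n-\beta}\le\cB(\kappa I)\le\int_{\T^n}\cB(A)\le C\int_{\T^n}\cP(A)_+ .
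$$
Raise this to the power $m/(n-\beta)$ and use \eqref{betaid}.
\end{proof}

\subsection{Construction of the Bellman function: proof of Theorem \ref{Bellman}}
\label{s4.1}
For a symmetric matrix $A$ and $s\in\R$ put
$$
\chi_A(s):=\begin{cases}\det(A-sI),& s<\la_2(A),\\[2pt] 0,& s\ge\la_2(A).\end{cases}
$$
This is a continuous function of $(A,s)$. Property (iii) will come from a comparison between the number of local minima of a function and the number of its saddles of index one; compare \cite{Gu} and \cite[Lemma 3.1]{CTW}.

\begin{lm}
\label{Morse}
Let $\vf\in C^\infty(\T^n)$ and $A=\kappa I+D^2\vf$. For every $s\ne\kappa$,
$$
\int_{\T^n}\chi_{A(x)}(s)\,dx\le\chi_{\kappa I}(s)=(\kappa-s)_+^n .
$$
\end{lm}

\begin{proof}
For $a\in\R^n$ consider the function
$$
\Phi_a(x)=\frac{\kappa-s}2\,|x|^2+\vf(x)-\langle a,x\rangle,\qquad x\in\R^n .
$$
Its Hessian is $A-sI$. Its critical points are the solutions of $T(x)=a$, where $T(x)=(\kappa-s)x+\nabla\vf(x)$. They form a bounded set. By Sard's theorem, for almost every $a$ they are nondegenerate and hence finite in number. Let $\nu_j(a)$ be the number of those of index $j$.

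Suppose that $s<\kappa$. Outside a large ball, $\Phi_a$ has positive radial derivative, and it tends to $+\infty$. So for large $L$ the set $U=\{\Phi_a\le L\}$ is diffeomorphic to a closed ball and has all the critical points in its interior. In terms of Betti numbers, the Morse inequalities \cite[\S5]{Mi} give
$$
\nu_0-\nu_1\le b_0(U)-b_1(U)=1 .
$$
If $s>\kappa$, the same description applies to $U=\{\Phi_a\ge-L\}$. Now $\Phi_a$ takes its least value on $\partial U$. The Morse inequalities for the pair $(U,\partial U)$ give
$$
\nu_0-\nu_1\le b_0(U,\partial U)-b_1(U,\partial U)=0,
$$
since $n\ge2$.

The map $T$ induces a map from $\T^n$ to the torus $Y=\R^n/(\kappa-s)\Z^n$, which has volume $|\kappa-s|^n$. The preimages of the class of $a$ correspond one-to-one to the critical points of $\Phi_a$. Where $A-sI$ is invertible, $\chi_A(s)$ equals $|\det(A-sI)|$ if the index is zero, equals $-|\det(A-sI)|$ if the index is one, and vanishes otherwise. By the area formula,
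$$
\int_{\T^n}\chi_{A(x)}(s)\,dx=\int_Y\bigl(\nu_0(a)-\nu_1(a)\bigr)\,da ,
$$
and the lemma follows.
\end{proof}

For $0<\gamma<1$ and $\la_2(A)>0$ define
$$
\cB_\gamma(A):=\int_0^\infty\bigl(\det A-\chi_A(s)\bigr)\,s^{-\gamma-1}\,ds .
$$
When $A$ ranges over a compact subset of $\{\la_2>0\}$, the difference $\det A-\chi_A(s)$ is bounded in absolute value by a constant times $\min\{s,1\}$. So $\cB_\gamma$ is well defined and continuous, and Fubini's theorem applies. By \eqref{null} and Lemma \ref{Morse},
\begin{equation}
\label{Jensen}
\int_{\T^n}\cB_\gamma(A)\ge\cB_\gamma(\kappa I)=\kappa^{n-\gamma}\int_0^\infty\bigl(1-(1-s)_+^n\bigr)\,s^{-\gamma-1}\,ds>0
\end{equation}
for every field $A$ as in Theorem \ref{Bellman}(iii).

We turn to the size of $\cB_\gamma$. It is governed by the harmonic mean of the $m$ largest eigenvalues,
$$
\ell=\ell(A):=m\Bigl(\sum_{j=2}^n\frac1{\la_j}\Bigr)^{-1}.
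$$

\begin{lm}
\label{Size}
Let $0<\gamma\le\beta$, and put $\theta_\gamma:=\frac1{mH}-\frac\gamma{n-\gamma}$. If $\la_2(A)>0$, then
$$
\cB_\gamma(A)\le\frac{\ell^{1-\gamma}\,\cP(A)_+}{\gamma(1-\gamma)}-\frac{\theta_\gamma}\gamma\,\ell^{n-\gamma}.
$$
\end{lm}

By \eqref{betaid}, $\theta_\beta=0$ and $\theta_\gamma>0$ for $\gamma<\beta$.

\begin{proof}
Put
$$
\Pi=\la_2\cdots\la_n,\qquad z=\frac{\la_1}\ell,\qquad u_j=\frac\ell{\la_j}\quad(2\le j\le n),\qquad q(t)=\prod_{j=2}^n(1-u_jt).
$$
The $u_j$ are positive and have mean one. The first zero of $q$ is $t_0=\la_2/\ell\le1$. On $[0,t_0]$ we have
$$
\chi_A(\ell t)=\ell\,\Pi\,(z-t)\,q(t),\qquad 0\le-q'(t)\le m .
$$
Introduce the integrals
$$
X=\int_0^{t_0}\bigl(-q'(t)\bigr)\,t^{-\gamma}\,dt,\qquad Z=\int_0^{t_0}q(t)\,t^{-\gamma}\,dt .
$$
Since $q(0)=1$, $q(t_0)=0$ and $t_0\le1$,
\begin{equation}
\label{Xbounds}
1\le X\le\frac m{1-\gamma},\qquad\int_0^{t_0}\bigl(-q'(t)\bigr)\,t^{1-\gamma}\,dt=(1-\gamma)Z .
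\end{equation}
Write $\det A-\chi_A(s)=-\int_0^s\chi_A'$, change the order of integration, and substitute $s=\ell t$. With the help of \eqref{Xbounds} this gives
\begin{equation}
\label{formula}
\begin{aligned}
\gamma\,\cB_\gamma(A)&=-\int_0^{\la_2}\chi_A'(s)\,s^{-\gamma}\,ds\\
&=\Pi\,\ell^{1-\gamma}\int_0^{t_0}\bigl(q(t)-(z-t)q'(t)\bigr)\,t^{-\gamma}\,dt\\
&=\Pi\,\ell^{1-\gamma}\,(zX+\gamma Z).
\end{aligned}
\end{equation}

Next we compare $Z$ with $X$. For $0\le t<t_0$ the function $u\mapsto u/(1-ut)$ is convex on $\{u:ut<1\}$. By Jensen's inequality,
$$
-\frac{q'(t)}{q(t)}=\sum_{j=2}^n\frac{u_j}{1-u_jt}\ge\frac m{1-t}.
$$
Multiply by $(1-t)\,q(t)\,t^{-\gamma}$ and integrate. By \eqref{Xbounds} we get $X-(1-\gamma)Z\ge mZ$, that is, $Z\le X/(n-\gamma)$. Hence \eqref{formula} yields
\begin{equation}
\label{almost}
\gamma\,\cB_\gamma(A)\le X\,\ell^{1-\gamma}\,\Pi\Bigl(z+\frac\gamma{n-\gamma}\Bigr)=X\,\ell^{1-\gamma}\Bigl(\frac{\Pi\,(1+mHz)}{mH}-\theta_\gamma\Pi\Bigr).
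\end{equation}

The eigenvalues of $\cof A$ are $\Pi$ and $zu_2\Pi,\dots,zu_n\Pi$. Therefore
$$
\cP(A)=\begin{cases}\Pi\,(1+mz),& z\ge0,\\[2pt] \Pi\,(1+mHz),& z<0.\end{cases}
$$
In both cases $\Pi\,(1+mHz)\le H\,\cP(A)_+$. Also $\Pi\ge\ell^m$, by the inequality between the geometric and harmonic means. Insert these two bounds in \eqref{almost}. Then use $X\le m/(1-\gamma)$ in the first term and $X\ge1$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bellman}]
Let $\gamma=\beta/2$, and define
$$
\cB:=\cB_\beta+\cB_\gamma .
$$
The first summand determines the exponent. The second controls large matrices and is responsible for the endpoint estimate.

Properties (i) and (iii) follow from \eqref{Jensen}. To prove (ii), put $\mu=\cP(A)_+$, so that $0\le\mu\le1$. Lemma \ref{Size}, applied to both summands, gives
$$
\cB(A)\le C\mu\,\bigl(\ell^{1-\beta}+\ell^{1-\gamma}\bigr)-c\,\ell^{n-\gamma}\le\mu\,\Bigl(C\ell^{1-\beta}+C\ell^{1-\gamma}-c\,\ell^{n-\gamma}\Bigr).
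$$
Since $0<1-\beta<1-\gamma<n-\gamma$, the last factor is bounded above on $0<\ell<\infty$. This proves (ii), and with it all the results of Section \ref{s2.2}.
\end{proof}

\section{Conclusion}
\label{s5}

We have shown that a bound $H$ on the eigenvalue ratio of the strain places the derivative in weak $L^{nH/(H-1)}$, and that no more is true. For $\delta$-monotone mappings this replaces the powers $H^{n-1}$ and $H^{n/2}$, which come from the outer dilatation and from the norm of $\cS$, by $H$ itself.

Two larger problems are left open by this work. The first is \eqref{conj} for arbitrary quasiconformal maps. For such a map the stretch tensor $M=(Df^tDf)^{1/2}$ lies in $\cK_H$, and neither Lemma \ref{Solve} nor Theorem \ref{MainEst} requires $M$ to be a strain. What fails is Lemma \ref{Pair}: when the rotational part of $Df$ varies, $\int M:\cof A$ is no longer determined by averages. A bound for this integral that is insensitive to the rotation seems to be the missing step.

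The second is Gehring's conjecture that the exponent in \eqref{conj}, with $H=K^{1/(n-1)}$, is correct for maps of maximal dilatation $K$. It is stronger than \eqref{conj}, and our argument does not give it even for monotone fields. The operator $\cP$ sees only the extreme eigenvalues of the strain, whereas the inner dilatation depends on all of them. A different test field, and perhaps a different Bellman function, would be needed.

\end{document}
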